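\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,dsfont,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\1}{\mathds{1}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\bE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}

\title{Linear time mixing and exponential relaxation for the FA-2f model in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

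\begin{abstract}
We prove linear time pre-cutoff for the two-spin facilitated Fredrickson--Andersen model (FA-2f) on a box in $\Z^d$, for every $d\ge2$ and every $q\in(0,1)$. In this model a spin is resampled at rate one, to $0$ with probability $q$, whenever at least two of its neighbours are $0$. We also prove that the process on $\Z^d$ converges exponentially fast to equilibrium from any product measure with a positive density of zeros, and we determine all its stationary measures. This settles three conjectures on kinetically constrained models for their basic cooperative, non-oriented example. The first two statements were known for $q$ close to $1$. The main step is to show that relative entropy cannot be transported over long distances, whatever the boundary does. It follows that a region which has reached equilibrium is likely to be in equilibrium at any later time, in any environment. A renormalisation and a weighted path coupling then give the linear and exponential bounds.
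\end{abstract}

\maketitle

\section{Introduction}

Kinetically constrained models (KCMs) are $0$-$1$ spin systems that were proposed as a purely dynamical explanation for the slowing down of glass-forming liquids \cite{FA}; see the monograph \cite{HT}. Each spin is resampled at rate one, taking the value $0$ with probability $q$, but only while enough nearby spins are $0$. The original example is the FA-2f model, which requires two zeros among the nearest neighbours. It has no preferred direction, and it is cooperative: no finite group of zeros can travel on its own.

The stationary FA-2f process is well understood. Its spectral gap is positive for all $q>0$ \cite{CMRT}, and the sharp asymptotics of its infection time as $q\to0$ are known \cite{HMT}. Away from equilibrium the usual tools are unavailable, since the process is not attractive, has blocked configurations, and satisfies no uniform logarithmic Sobolev inequality. Three conjectures describe what is expected of a KCM in its ergodic regime, which for FA-2f means all $q>0$. First, the mixing time of a box with facilitating boundary should be linear in its side \cite[Conjecture 7.30]{HT}. Second, the process on $\Z^d$ should relax exponentially fast after a quench from another density; see \cite[Section 3]{HfT} and \cite[Chapter 7]{HT}. Third, every stationary measure should be a mixture of equilibrium measures conditioned on an ergodic component \cite[Section 2]{MST}.

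The results in the literature that hold at all densities rely largely on orientation. For the East model see \cite{CFM,GLM}. For general oriented constraints, Chleboun \cite{Ch} proved linear time pre-cutoff, improving the $O(n\log n)$ bound of \cite{CM}, and Lin and Smith \cite{LS} then obtained cutoff and a limit shape for the North-East model. These proofs use the fact that a site does not influence the sites that constrain it. For the non-cooperative FA-1f model there are results at large enough $q$, see \cite{BCMRT,MST}, and with added noise \cite{GM}; the positivity condition behind \cite{GM} fails for FA-2f. For FA-2f itself, Hartarsky and F.~Toninelli \cite{HfT} proved the first two conjectures when $q$ is close to $1$, by a comparison with a contact process which applies to general constraints. Detailed balance for stationary measures is obtained in \cite{MST} in one dimension or under translation invariance.

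In this paper we prove all three conjectures for FA-2f, for every $q\in(0,1)$ and $d\ge2$ (Theorems \ref{th:mix}, \ref{th:exp} and \ref{th:stat}).

The obstacle is the following. The surroundings of an equilibrated region could wait for a rare fluctuation, such as a slab of ones, and then lock it in by withdrawing their zeros. A boundary controlled by an adversary can do this, and eventually freezes the whole region. We must show that the true dynamics cannot. Such behaviour consumes relative entropy, so we study how entropy moves. In the method of Holley and Stroock \cite{HS}, the entropy flux through a surface is bounded by the \emph{square root} of the nearby entropy production, and this restricts their method to $d\le2$. We show that, after a short delay, the flux is bounded by the entropy production \emph{itself}. The input is an equilibrium estimate, namely fast relaxation on every ergodic component of every box. It is used in a way reminiscent of the detectability lemma for quantum spin systems \cite{AALV}.

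It follows that a box spends only a polynomial amount of time out of local equilibrium, over a stretched exponential time horizon. We use this to correct approximately superharmonic functions, scale after scale, and conclude that equilibrium droplets persist for all time. Persistent droplets provide the zeros needed for bootstrap percolation, and this leads to a monotone notion of a good cube. In a good region a discrepancy between two copies of the process can be erased. Finally, as in \cite{Ch}, a failure to couple is traced backwards in time to a linear number of unlikely events. Here the witnesses are Toom cycles \cite{To,SST}; Toom's argument was brought to KCMs in \cite{HfT}.

\section{Models and main results}

\subsection{Notation and preliminaries}

Fix $d\ge2$ and $q\in(0,1)$, and put $p=1-q$. We write $e_1,\dots,e_d$ for the standard basis and $\|\cdot\|$ for the supremum norm on $\Z^d$, in which distances are measured unless stated otherwise. Let $B(x,r)=\{y:\|y-x\|\le r\}$ and $\Lambda_n=\{1,\dots,n\}^d$. A \emph{box} is a product of finite integer intervals, whose cardinalities are its \emph{sides}. A \emph{segment} is a set of consecutive sites on a line parallel to an axis.

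A set is \emph{empty} in a configuration $\eta\in\{0,1\}^{\Z^d}$ if $\eta\equiv0$ on it, and \emph{full} if $\eta\equiv1$ on it. Configurations are ordered coordinatewise, so a decreasing event is preserved by adding zeros. We write $\mu_q$ for the product measure under which each spin is $0$ with probability $q$.

The \emph{closure} $[\eta]$ is the smallest set that contains the zeros of $\eta$ and contains every site having two neighbours in it. For a box $B$, let $[\eta]_B\subseteq B$ be the closure of the zeros of $\eta$ in $B$. We say that $B$ is \emph{spanned} if $[\eta]_B=B$, and denote this decreasing event by $\cS(B)$. It is classical \cite{AL} that a closure is a union of boxes, possibly infinite, at mutual $\ell^1$-distance at least $3$. In particular, it contains the bounding box of each of its connected subsets.

\subsection{The FA-2f dynamics}

Each site carries an independent rate one Poisson clock, and each ring carries an independent coin equal to $0$ with probability $q$. Let $c_x(\eta)$ be the indicator that at least two neighbours of $x$ are $0$. A ring at $x$ is \emph{legal} if $c_x=1$, and the spin at $x$ is then replaced by the coin. The generator is
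\[
\cL=\sum_x\cL^x,\qquad \cL^xf=c_x(\pi_xf-f),
\]
where $\pi_x$ averages over the spin at $x$. We write $P_t$ for the semigroup. The measure $\mu_q$ is reversible.

For finite $\Lambda$, the process on $\Lambda$ with \emph{facilitating boundary conditions} is obtained by fixing all spins outside $\Lambda$ to $0$. It is irreducible on $\Omega_\Lambda=\{\eta:\eta\equiv0\text{ off }\Lambda\}$ and reversible for the product measure. When $\Lambda=\Lambda_n$ we call this measure $\pi_n$, and set
\[
d_n(t)=\max_{\eta}\|P_t(\eta,\cdot)-\pi_n\|_{\rm TV},\qquad t^{(n)}_{\rm mix}(\varepsilon)=\inf\{t:d_n(t)\le\varepsilon\}.
\]

\subsection{Main results}

\begin{theorem}\label{th:mix}
For every $d\ge2$ and $q\in(0,1)$ there is $C=C(q,d)$ such that FA-2f on $\Lambda_n$ with facilitating boundary conditions satisfies $d_n(t)\le e^{-t/C}$ for all $t\ge Cn$. Moreover, for every $\varepsilon\in(0,1)$ and all large $n$,
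\[
C^{-1}n\le t^{(n)}_{\rm mix}(\varepsilon)\le Cn .
\]
\end{theorem}

\begin{theorem}\label{th:exp}
For every $d\ge2$, $q\in(0,1)$ and $q_0\in(0,1]$ there is $C=C(q,q_0,d)$ with the following property. Let $\nu$ be $\mu_{q_0}$, or any law stochastically smaller than $\mu_{q_0}$. Then FA-2f on $\Z^d$ satisfies, for all local $f$ and $t\ge0$,
\[
\int\nu(d\eta)\,\bigl|P_tf(\eta)-\mu_q(f)\bigr|\le C\,\|f\|_\infty\,|\supp f|\,e^{-t/C}.
\]
\end{theorem}

For a possibly infinite box $R$, let $\mu_q^R$ be the limit of the law of the spins in $R_k$ under $\mu_q(\cdot\mid\cS(R_k))$, as finite boxes $R_k$ increase to $R$. Its existence is checked in Section \ref{sec:stat}. For a closure $\beta$, let $\mu_q^\beta$ be the product of the measures $\mu_q^R$ over the boxes of $\beta$, with all other spins equal to $1$.

\begin{theorem}\label{th:stat}
For every $d\ge2$ and $q\in(0,1)$, each stationary measure $\mu$ of FA-2f on $\Z^d$ is reversible, and $\mu=\int\mu_q^{[\eta]}\,\mu(d\eta)$. In particular, $\mu_q$ is the only stationary measure under which $[\eta]=\Z^d$ almost surely.
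\end{theorem}

\begin{remark}
We do not prove cutoff, and we do not treat general constraints. The first step of the proof, Proposition \ref{prop:gap}, relies on closures being unions of boxes. This fails already when three zeros are required.
\end{remark}

\section{Proofs of the main results}

\subsection{Conventions and bootstrap percolation}

Until Section \ref{sec:stat} we work on $\Omega_\Lambda$, for an arbitrary finite $\Lambda$. The reversible measure $\pi$ is regarded as a product measure over $\Z^d$ whose factors off $\Lambda$ are concentrated at $0$. Boxes need not lie in $\Lambda$, and rings off $\Lambda$ have no effect. We write $\pi_B$ and $\Var_B$ for the mean and variance over the spins in $B$.

Constants $c,C>0$ depend only on $q$ and $d$ unless stated otherwise, and never on $\Lambda$. We write
\[
\delta(r)\quad\text{for a function of the form}\quad C\exp(-r^{c}),
\]
which may change from line to line. Thus $r^C\delta(r)$, $\delta(r)^c$ and $\delta(r^c)$ are all at most $\delta(r)$. Length scales are taken to be large, and we omit integer parts.

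For a box $B$, let $\cL_B$ and $P^B_t$ be the generator and semigroup of the dynamics in $B$ in which only the zeros in $B$ count towards the constraint. Its moves preserve $[\eta]_B$, and $[\eta]_B$ can be emptied by such moves. Its ergodic components are therefore the level sets of $[\eta]_B$, and
\[
E_Bf=\pi\bigl(f\mid[\eta]_B,\ \eta_{B^c}\bigr)
\]
is the orthogonal projection on $\ker\cL_B$. If $B\subseteq B'$ then $E_{B'}E_B=E_{B'}$.

Slice a box into \emph{layers} orthogonal to a longest side. A \emph{cut} is a spanned union of consecutive layers.

\begin{lemma}\label{lem:bp}
Let $R$ be a box.
\begin{enumerate}[(a)]
\item If $R$ contains a spanned box with two sides at least $m$, and no full segment of $m$ sites, then $R$ is spanned.
\item If two sides of $R$ are at least $r$ and none exceeds $r^3$, then $\pi(\cS(R))\ge1-\delta(r)$.
\item If $R$ is spanned, then neither extreme layer is full and no two consecutive layers are full. Conversely, if $R$ has a cut and no two consecutive layers are full, then $[\eta]_R$ contains all layers except full extreme ones.
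\item If $R\subseteq[\eta]_B$ and the event $A$ depends only on $R$, then $E_B\1_A(\eta)\le\pi(A)/\pi(\cS(R))$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Each face adjacent to the smaller box contains a segment of $m$ sites, hence a zero. So the box can be extended one face at a time.

(b) Growing from a corner, a two-dimensional square of any size is spanned with probability at least $q\prod_{k\ge1}(1-p^k)^2>0$. Apply (a) with $m=\sqrt r$, using $\sqrt r$ disjoint squares and a union bound over segments.

(c) A site in a pair of consecutive layers, or in an extreme layer, has at most one neighbour in the rest of $R$. This gives the first claim. For the second, if a layer is in the closure and one of the next two layers has a zero, then the closure extends to that layer.

(d) Replacing $\eta_R$ by any element of $\cS(R)$ does not change $[\eta]_B$. Hence, given the component and the spins outside $R$, the law in $R$ is $\pi$ conditioned on a superset of $\cS(R)$.
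\end{proof}

\subsection{Relaxation on ergodic components}

Let $\Theta(\ell)$ be the largest inverse spectral gap of $\cL_B$ on an ergodic component, over all $\Lambda$ and all boxes $B$ with sides at most $\ell$. It is finite, since up to translation there are finitely many such chains.

\begin{proposition}\label{prop:gap}
For all $\ell\ge3$ we have $\Theta(\ell)\le C(\log\ell)^C$.
\end{proposition}

Given a scale $w$, call a box \emph{thick} if two of its sides are at least $\sqrt w$, and \emph{thin} otherwise. Call it \emph{fine} if it is thick and spanned, or thin and has a cut. This is a decreasing event, and
\begin{equation}\label{eq:fine}
\pi(R\text{ is fine})\ge1-\delta(w)\qquad\text{if the longest side of $R$ lies in }[w,3w].
\end{equation}
For thick boxes this is Lemma \ref{lem:bp}(b). A thin box with second longest side $b<\sqrt w$ contains $\sqrt w$ disjoint groups of $b$ consecutive layers. Each is spanned with probability at least $c$, by Lemma \ref{lem:bp}(b) if $b$ is large and trivially otherwise.

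\begin{lemma}\label{lem:local}
For every box $R$ and $x\in R$, we have $\pi\bigl(x\notin[\eta]_{R\cap B(x,w)}\mid\cS(R)\bigr)\le\delta(w)$.
\end{lemma}

\begin{proof}
We may assume that $R'=R\cap B(x,w)$ differs from $R$. By \eqref{eq:fine} and the Harris inequality, $R'$ is fine with conditional probability at least $1-\delta(w)$. This suffices if $R'$ is thick. If $R'$ is thin, it is a union of layers of $R$. By Lemma \ref{lem:bp}(c), $[\eta]_{R'}$ can then miss only extreme layers of $R'$ that are not extreme in $R$, and these do not contain $x$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gap}]
It suffices to show that $\Theta(\ell)\le C\Theta(\sqrt\ell)$ for large $\ell$. On a component, the dynamics is a product over the boxes of the closure. So we need only consider $\mu=\pi(\cdot\mid\cS(R))$, for a box $R$ whose longest side lies in $[\sqrt\ell,\ell]$.

Put $w=\ell^{1/3}$. Divide each side of $R$ that is at least $w$ into intervals with lengths in $[w,2w]$. This partitions $R$ into \emph{cells}. Let $\cG\subseteq\cS(R)$ be the event that, in addition, all cells are fine. Let $\cB$ be the family of non-empty boxes $R\cap B(wz,bw)$, $z\in\Z^d$, where $b=b(q)$ is a large constant. These boxes have sides at most $\sqrt\ell$, and each site lies in at most $C$ of them. Set
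\[
\mathcal E(f)=\sum_{B\in\cB}\mu\bigl((f-E_Bf)^2\bigr)\le C\,\Theta(\sqrt\ell)\,\mu(-f\cL_Rf).
\]
We prove that $\mu(f^2)\le C\mathcal E(f)$ whenever $\mu(f\mid\cG)=0$, which gives the claim.

\emph{The complement of $\cG$.} For $B\in\cB$, let $A_B$ be the event that some $x\in[\eta]_B$ is not in $[\eta]_{B\cap B(x,w)}$, or that some cell contained in $[\eta]_B$ is not fine. Apply Lemma \ref{lem:local}, \eqref{eq:fine} and the Harris inequality in each box of $[\eta]_B$. This gives $E_B\1_{A_B}\le\delta(w)$.

Suppose that $\eta\in\cS(R)$ lies in no $A_B$, and let $X=\{x\in R:x\in[\eta]_{R\cap B(x,w)}\}$. If $y\in R$ has two neighbours in $X$, choose $B\in\cB$ containing $R\cap B(y,w+1)$. Then $y\in[\eta]_B$, and hence $y\in X$. Since $X$ contains the zeros in $R$, we get $X=R$. Each cell is therefore contained in some $[\eta]_B$, and so is fine. Thus the events $A_B$ cover $\cS(R)\setminus\cG$, and
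\begin{equation}\label{eq:offG}
\mu(f^2\1_{\cG^c})\le2\mathcal E(f)+2\sum_{B\in\cB}\mu\bigl((E_Bf)^2\1_{A_B}\bigr)\le2\mathcal E(f)+\delta(\ell)\mu(f^2).
\end{equation}

\emph{The event $\cG$.} Let $\mu'=\pi(\cdot\mid\cG)$. We claim that
\begin{equation}\label{eq:block}
\Var_{\mu'}(f)\le\sum_J\mu'\bigl(\Var_{\mu'}(f\mid\eta_{J^c})\bigr)
\end{equation}
for a suitable family of blocks $J$. If $R$ is thick, then $\mu'$ is a product over cells, and we take the cells as blocks.

If $R$ is thin, number the cells consecutively. Put $k=\lceil7q^{-2}\rceil$ and take as blocks the unions of the cells with numbers in $\{i+1,\dots,i+k\}$, $i\in\Z$. By Lemma \ref{lem:bp}(c), cells interact under $\mu'$ only through the condition that two adjacent layers are not both full. Resample each block at rate one, and consider two configurations that differ in one cell. The $k$ blocks containing that cell remove the difference. For each of the at most two blocks adjacent to it, sample the cells one by one, moving away from the difference, independently in the two copies. Once both copies produce a cell whose last layer is not full, the remaining cells can be sampled identically. Since $\cG$ is decreasing, this happens at each step with probability at least $q^2$. Moreover, configurations in $\cG$ that differ in $j$ cells are joined within $\cG$ by $2j$ single-cell changes. The expected path distance therefore decreases at rate at least $k-6q^{-2}\ge1$. By path coupling the block dynamics has gap at least one \cite[Chapters 13 and 14]{LP}, which is \eqref{eq:block}.

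In both cases choose $B\in\cB$ containing $J$ and its neighbours in $R$. On $\cG$ we have $J\subseteq[\eta]_B$, so $E_Bf$ depends only on $\eta_{J^c}$. The term of $J$ in \eqref{eq:block} is thus at most $\mu'((f-E_Bf)^2)$. Each $B$ is used at most $C$ times, so $\mu(f^2\1_\cG)\le C\mathcal E(f)$. Adding \eqref{eq:offG} completes the proof.
\end{proof}

For a probability density $f$ with respect to $\pi$, we measure the entropy production at $y$ by
\[
\sigma_y(f)=\pi\bigl(c_y\Var_y\sqrt f\bigr).
\]
Since $f\le2(E_B\sqrt f)^2+2(\sqrt f-E_B\sqrt f)^2$, for $g\ge0$ and $B$ with sides at most $\ell$ we have
\begin{equation}\label{eq:rare}
\pi(fg)\le2\|E_Bg\|_\infty+2\|g\|_\infty\,\Theta(\ell)\sum_{y\in B}\sigma_y(f).
\end{equation}

\subsection{Processes with a driven boundary}

\begin{definition}
Let $B$ be a box. A \emph{$B$-process} is an $\Omega_\Lambda$-valued process whose spins in $B$ follow the graphical construction, while the spins outside $B$ are arbitrary and predictable. The filtration may be any for which the marked clocks in $B$ are Poisson processes.
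\end{definition}

FA-2f is a $B$-process. A $B$-process is also a $B'$-process for each $B'\subseteq B$, and it remains a $B$-process when restarted at a stopping time. Initial conditions refer to the spins in $B$.

Let $A$ be an event depending on $B$, with hitting time $\theta_A$, and let $\gamma>0$. Taking suprema over $B$-processes started from $\eta$, define
\[
U(\eta)=\sup\bE\int_0^\infty e^{-\gamma t}\1_A(\eta(t))\,dt,\qquad V(\eta)=\sup\bE\,e^{-\gamma\theta_A},\qquad u_t(\eta)=\sup\bP(\eta(t)\in A).
\]
These functions depend only on $B$. On all of $\Omega_\Lambda$ they satisfy the dynamic programming inequalities
\begin{equation}\label{eq:dp}
\cL U\le\gamma U-\1_A,\qquad\cL V\le\gamma,\qquad\cL u_t\le\partial_tu_t,
\end{equation}
obtained by holding the outside spins fixed for a short time and then continuing optimally. If events $A_i$ depend on disjoint boxes $B_i\subseteq B$, with associated functions $u^i_t$, then $s\mapsto\prod_iu^i_{t-s}(\eta(s))$ is a supermartingale. Hence every $B$-process started from $\eta$ satisfies
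\begin{equation}\label{eq:product}
\bP\Bigl(\eta(t)\in\bigcap_iA_i\Bigr)\le\prod_iu^i_t(\eta).
\end{equation}

A \emph{chain} is a sequence of rings, at increasing times, whose successive sites are neighbours. In a time interval of length $t$, a chain of $k$ rings starts (or ends) next to a given site with probability at most $(2dt)^k/k!$. Discrepancies spread only along chains. So two processes with the same initial state, clocks and coins in $B(x,r)$, and arbitrary boundary behaviour, agree in $B(x,r-w)$ up to time $2\sqrt w$, except with probability $r^d\delta(w)$. We refer to this as \emph{finite speed of propagation}.

\subsection{Entropy is not transported}

The following lemma shows that the effect of one update soon becomes small on every ergodic component. It is important that $h$ may depend on all the spins.

\begin{lemma}\label{lem:key}
Let $\Delta\supseteq B(x,2w)$ be a box and $\|h\|_\infty\le1$. Then $E_{B(x,2w)}\bigl|P^\Delta_{\sqrt w}\,\cL^xh\bigr|\le\delta(w)$ pointwise.
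\end{lemma}

\begin{proof}
Let $E_0,E_1,E_2$ be the projections associated with $B_0=B(x,1)$, $B_1=B(x,w)$ and $B_2=B(x,2w)$. Put $\tau=\sqrt w$. We first show that
\begin{equation}\label{eq:cone}
\|E_{i+1}P^\Delta_t(1-E_i)g\|_\infty\le\delta(w)\|g\|_\infty,\qquad i=0,1,\quad t\le\tau.
\end{equation}
Let $\Pi_y$ be the Markov operator of one ring at $y$. Then $P^\Delta_t$ is the expectation of $\Pi_{y_1}\cdots\Pi_{y_k}$, where $y_1,\dots,y_k$ are the sites of the rings in chronological order. Call a ring relevant if it begins a chain, possibly of length one, that ends in or next to $B_i$. The operator of an irrelevant ring commutes with $E_i$ and with the operators of all later relevant rings. Hence
\[
\Pi_{y_1}\cdots\Pi_{y_k}(1-E_i)=\Pi_{\rm rel}\,(1-E_i)\,\Pi_{\rm irr},
\]
where $\Pi_{\rm rel}$ and $\Pi_{\rm irr}$ are the ordered products over the two kinds of rings. Except with probability $\delta(w)$, all neighbours of all relevant rings lie in $B_{i+1}$. In that case $E_{i+1}\Pi_{\rm rel}=E_{i+1}$, and $E_{i+1}(1-E_i)=0$. This proves \eqref{eq:cone}.

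Let $h_t=P^\Delta_t\cL^xh$. Since $E_0\cL^x=0$, \eqref{eq:cone} gives $|E_1h_t|\le\delta(w)$. Write $\Gamma_B(g)=\cL_B(g^2)-2g\cL_Bg$, so that $\Gamma_\Delta\ge\Gamma_{B_1}$. With $\Theta=\Theta(2w+1)$, the Poincar\'e inequality on each component gives
\[
E_1\Gamma_{B_1}(h_t)\ge\frac2\Theta\bigl(E_1(h_t^2)-(E_1h_t)^2\bigr)\ge\frac2\Theta E_1(h_t^2)-\delta(w).
\]
Set $\psi(t)=E_2P^\Delta_{\tau-t}(h_t^2)$. We use \eqref{eq:cone} once to insert $E_1$ and once to remove it:
\[
\psi'(t)=-E_2P^\Delta_{\tau-t}\Gamma_\Delta(h_t)\le-E_2P^\Delta_{\tau-t}E_1\Gamma_{B_1}(h_t)+\delta(w)\le-\frac2\Theta\psi(t)+\delta(w).
\]
By Proposition \ref{prop:gap}, $E_2(h_\tau^2)=\psi(\tau)\le4e^{-2\tau/\Theta}+\delta(w)\le\delta(w)$. Cauchy--Schwarz concludes the proof.
\end{proof}

\begin{proposition}[Insulation]\label{prop:ins}
Write $B_j=B(x,j)$. Consider any $B_{2r}$-process, and let $f_j(t)$ be the density of its law in $B_j$ at time $t$. Then, for all $t\ge0$:
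\begin{enumerate}[(a)]
\item if the initial law is $\pi$, then $\pi|f_r(t)-1|\le(1+t)\delta(r)$;
\item for any initial law, $\int_0^t\sum_{y\in B_r}\sigma_y(f_{r+1}(s))\,ds\le Cr^{d+1}+t\delta(r)$;
\item for any initial law and any event $A$ depending on $B_r$,
\[
\bE\int_0^t\1_A(\eta(s))\,ds\le r^{d+2}+t\bigl(2\|E_{B_r}\1_A\|_\infty+\delta(r)\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
We may assume that the densities are positive, by running the stationary process instead with a small probability which is then sent to zero. Put
\[
H_j=\pi(f_j\log f_j),\qquad I_j=\sum_{y\in B_{j-1}}\sigma_y(f_j),\qquad w=r^{1/(d+4)},\qquad\tau=\sqrt w.
\]
By convexity of $(a,b)\mapsto(\sqrt a-\sqrt b)^2$, the quantity $\sigma_y(f_j)$ increases with $j$ once $y\in B_{j-1}$.

Let $r\le j\le3r/2$. We have $H_j'(t)=\sum_{y\in B_j}\bE[(\cL^y\log f_j)(\eta(t))]$. The sites of $B_{j-1}$ contribute at most $-I_j$, because $(a-b)\log(a/b)\ge(\sqrt a-\sqrt b)^2$.

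Now fix $y\in\Lambda\cap B_j\setminus B_{j-1}$ and $t\ge\tau$. Let $\eta^y$ denote $\eta$ flipped at $y$. Let $\rho(\eta)=\log(f_j(\eta^y)/f_j(\eta))$ at time $t$, and let $\bar\rho$ be its truncation to $[-w,w]$. Then $\rho\le\bar\rho+e^{\rho-w}$ and $\bE e^{\rho(\eta(t))}\le C$. Also $\bar\rho(\eta)=h(\eta^y)-h(\eta)$ for $h=-\bar\rho/2$. So the contribution of $y$ is at most $\bE[\cL^yh(\eta(t))]+\delta(r)$. With $\Delta=B_{j+3w}$, finite speed of propagation, Lemma \ref{lem:key} and \eqref{eq:rare} give
\begin{align*}
\bE[\cL^yh(\eta(t))]&\le\pi\bigl(f_{j+3w}(t-\tau)\,|P^\Delta_\tau\cL^yh|\bigr)+\delta(r)\\
&\le2w\,\Theta(4w+1)\sum_{y'\in B(y,2w)}\sigma_{y'}\bigl(f_{j+3w}(t-\tau)\bigr)+\delta(r).
\end{align*}
When we sum over $y$, each $y'$ occurs at most $Cw^d$ times, and it lies in $B_{j+3w-1}\setminus B_{j-3w-1}$. Put $\kappa=w^{d+2}$. By the monotonicity of $\sigma_y(f_j)$ in $j$, for $t\ge\tau$,
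\[
H_j'(t)\le-I_j(t)+\kappa\,(I_{j+3w}-I_{j-3w})(t-\tau)+\delta(r).
\]
Fix $t\ge0$ and let $J_j=\int_0^tI_j$. Integrating, we obtain
\begin{equation}\label{eq:hole}
H_j(t)+J_j\le X+\kappa(J_{j+3w}-J_{j-3w}),\qquad X:=\sup_{s\le\tau}H_{3r/2}(s)+\int_0^\tau I_{3r/2}+t\delta(r).
\end{equation}
Since $J_{j-3w}\le J_j$, this implies
\[
J_{j-3w}-X\le\frac{\kappa}{1+\kappa}(J_{j+3w}-X).
\]
We iterate $r/(20w)=\kappa w/20$ times and use the trivial bound $J_j\le Cr^dt$. The result is
\begin{equation}\label{eq:J}
J_{r+3w}\le X+t\delta(r).
\end{equation}

We always have $X\le Cr^{d+1}+t\delta(r)$. This proves (b), and (c) follows from (b) and \eqref{eq:rare}. Suppose now that the initial law is $\pi$. Comparison with the stationary process gives $\pi|f-1|\le\delta(r)$ for $f=f_{3r/2}(s)$ and $s\le\tau$. Since $\sigma_y(f)\le\pi|f-1|$ and $\pi(f\log f)\le Cr^d\pi|f-1|$, we get $X\le(1+t)\delta(r)$. By \eqref{eq:J} and \eqref{eq:hole} with $j=r$, we have $H_r(t)\le(1+t)\delta(r)$. Pinsker's inequality gives (a).
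\end{proof}

\subsection{Persistence}

Part (a) of Proposition \ref{prop:ins} keeps a droplet of radius $r$ in equilibrium up to time $1/\delta(r)$. We need far longer times. The next result shows that the time limit is set only by the distance $R$ to the driven boundary.

\begin{proposition}[Persistence]\label{prop:pers}
Let $A$ depend on $B(x,r)$. Suppose that every $B(x,r)$-process with initial law $\mu$ satisfies $\bP(\eta(t)\in A)\le(1+t)\delta(r)$ for all $t$. Then there is a function $V\ge0$ of the spins in $B(x,r)$, with $\mu(V)\le\delta(r)$, such that for all $R\ge r$ and $t\ge0$, every $B(x,R)$-process started from any $\eta$ satisfies
\[
\bP(\eta(t)\in A)\le V(\eta)+t\,\delta(R).
\]
The constants in the conclusion depend only on $q$, $d$ and the constants in the hypothesis.
\end{proposition}

\begin{proof}
Write $B_j=B(x,j)$, $\tau_r=\sqrt{r/2}$ and $\gamma_r=\exp(-r^a)$, where $a>0$ is sufficiently small. Call $V:\Omega_\Lambda\to[0,1]$ \emph{$r$-admissible} if it depends only on $B_r$ and $\cL V\le\gamma_r$.

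\emph{One step.} We claim that for each $r$-admissible $V$ there is a $4r$-admissible $V'$ such that, for all $B_{4r}$-processes started from $\eta$,
\begin{equation}\label{eq:step}
\bE V(\eta(\tau_r))\le V'(\eta)\le V(\eta)+\delta(r).
\end{equation}
Let $\Delta=B_{2r}$ and $F=P^\Delta_{\tau_r}V$. Then $F\le V+\tau_r\gamma_r$ and
\[
\cL_\Delta F=\sum_{y\in B_r}P^\Delta_{\tau_r}\cL^yV\le\gamma_r .
\]
There is $\delta_0=\delta(r)$, not depending on $a$, such that
\[
\bE V(\eta(\tau_r))\le F(\eta)+\delta_0,\qquad|\cL F-\cL_\Delta F|\le\delta_0,\qquad E_\Delta|\cL_\Delta F|\le\delta_0^2 .
\]
The first two bounds follow from finite speed of propagation; for the second, note that the generators differ only at the boundary sites of $\Delta$. The third is Lemma \ref{lem:key} with $w=r/2$. So the event $A'=\{\cL_\Delta F>\delta_0\}$ satisfies
\[
\cL F\le\gamma_r\1_{A'}+2\delta_0,\qquad E_\Delta\1_{A'}\le\delta_0 .
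\]
Let $U$ be the function in \eqref{eq:dp} for the event $A'$, the box $B_{4r}$ and $\gamma=\gamma_{4r}$. By Proposition \ref{prop:ins}(c), $U\le(2r)^{d+2}+\delta(r)/\gamma_{4r}\le r^{d+3}$ if $a$ is small. Therefore
\[
\cL(F+\gamma_rU)\le2\delta_0+\gamma_r\gamma_{4r}r^{d+3}\le\gamma_{4r}.
\]
This bound survives taking the minimum with a constant. Hence $V'=\min\{1,F+\gamma_rU+\delta_0\}$ is $4r$-admissible and satisfies \eqref{eq:step}.

\emph{Iteration.} Let $V_0=\sup\bE e^{-\gamma_r\theta_A}$, the supremum being over $B_r$-processes. Then $V_0\ge\1_A$, and $V_0$ is $r$-admissible by \eqref{eq:dp}. After $\theta_A$ the process stays in $A$ until the next ring in $B_r$. So, for small $a$,
\[
\mu(V_0)\le(1+|B_r|)\int_0^\infty e^{-\gamma_rt}(1+t)\delta(r)\,dt\le\delta(r).
\]
Let $r_j=4^jr$, and construct $r_j$-admissible functions $V_j$ by repeating the first step. Put $t_j=\tau_{r_0}+\dots+\tau_{r_{j-1}}$. Given $t$ and $R$, take the largest $j$ with $t_j\le t$ and $r_j\le R$. By \eqref{eq:step},
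\[
\bP(\eta(t)\in A)\le\bE V_j(\eta(t-t_j))\le V_0(\eta)+\sum_{i\ge0}\delta(r_i)+(t-t_j)\gamma_{r_j}.
\]
Either $t-t_j<\tau_{r_j}$ or $r_j>R/4$. So the last term is at most $\delta(r)+t\delta(R)$, and we can take $V=V_0+\delta(r)$.
\end{proof}

\subsection{Good cubes}

We now construct a decreasing event, likely at every positive density of zeros, which guarantees that a cube stays spanned.

Let $A_\ell(x)$ be the event that $B(x,\ell)$ is not spanned or contains a full segment of $\ell$ sites. It has $\pi$-probability at most $\delta(\ell)$. Apply Proposition \ref{prop:ins}(a), then Proposition \ref{prop:pers} with $r=2\ell$ and $\mu=\pi$, and then Markov's inequality. We find that, with $\pi$-probability at least $1-\delta(\ell)$, a configuration $\zeta$ is \emph{$\ell$-stable at $x$} in the following sense. For $R\ge2\ell$, every $B(x,R)$-process that initially agrees with $\zeta$ in $B(x,2\ell)$ satisfies
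\begin{equation}\label{eq:stable}
\bP(\eta(t)\in A_\ell(x))\le\delta(\ell)+t\delta(R),\qquad t\ge0.
\end{equation}

Any $\zeta$ can be \emph{written} into an empty region. Suppose that $B(x,3\ell)$ is empty and $m\ge3\ell$. Require that during $[0,m^{-d}]$ the sites $y\in B(x,2\ell)$ with $\zeta_y=1$ ring once each, with coin $1$, in non-increasing order of $y_1+y_2$, and that no other clock in $B(x,2m)$ rings. These rings are all legal. They produce $\zeta$ in $B(x,2\ell)$ and leave the rest of $B(x,2m)$ unchanged. This event has probability at least $m^{-C_\ell}$, for some $C_\ell\ge1$ depending also on $\ell$. The same bound holds for the event of no ring at all, which we use for times $t<m^{-d}$.

Fix $s=s(q,d)$ so large that $s$-stable configurations exist and the term $\delta(s)$ in \eqref{eq:stable} is at most $1/2$. Writing one of them, with $m=3s$, shows the following. If $B(y,3s)$ is initially empty and $R\ge6s$, then every $B(y,R)$-process satisfies
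\begin{equation}\label{eq:helper}
\bP(\eta(t)\in A_s(y))\le1-c+t\delta(R),\qquad t\ge0.
\end{equation}

Call a segment of $r$ sites \emph{rich} if it contains $r^{1/3}$ sites $y$ with $B(y,3s)$ empty, at distance more than $2\sqrt r$ from each other and from its ends. Under $\pi$ this has probability at least $1-\delta(r)$. The same holds under $\mu_{q_0}$, with constants depending on $q_0$.

\begin{lemma}\label{lem:rich}
Let $I\ni x$ be an initially rich segment of $r$ sites, and let $R\ge r$. Every $B(x,R)$-process satisfies $\bP(I\text{ is full at time }t)\le\delta(r)+t\delta(R)$ for all $t\ge0$.
\end{lemma}

\begin{proof}
If $I$ is full, then $A_s(y)$ occurs for each of the $r^{1/3}$ sites $y$. The cubes $B(y,\sqrt r)$ are disjoint and lie in $B(x,r)$. By \eqref{eq:product} and \eqref{eq:helper}, for every $B(x,r)$-process the probability is at most
\[
\min\bigl\{1,\,1-c+t\delta(\sqrt r)\bigr\}^{r^{1/3}}\le(1+t)\delta(r).
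\]
The inequality follows by distinguishing whether or not $t\delta(\sqrt r)\le c/2$. Now apply Proposition \ref{prop:pers} with $\mu$ the point mass at the initial configuration.
\end{proof}

The \emph{segments of level $j$} around $x$ are the $2d$ sets $\{x\pm(j+1)e_i+ke_{i+1}:1\le k\le j\}$, where $e_{d+1}=e_1$. If $B(x,j)$ is spanned and none of them is full, then $B(x,j+1)$ is spanned. Fix $\ell=\ell(q,d)\ge6s$ so large that:
\begin{itemize}
\item the errors in \eqref{eq:stable} and Lemma \ref{lem:rich} satisfy $\delta(\ell)+2d\sum_{j\ge\ell}\delta(j)\le1/2$;
\item for each $x$ there is an $\ell$-stable $\zeta$ in which all segments of levels $j\ge\ell$ around $x$ are rich.
\end{itemize}
Call $x$ an \emph{$m$-seed} if $B(x,3\ell)$ is empty and all segments of levels $\ell\le j<m$ around $x$ are rich. By the Harris inequality, the $\mu_{q_0}$-probability of this event is bounded below uniformly in $m$.

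\begin{lemma}\label{lem:seed}
Let $x$ be initially an $m$-seed, with $m\ge3\ell$, and let $R\ge2m$. Every $B(x,R)$-process satisfies, for all $t\ge0$,
\[
\bP(B(x,m)\text{ is not spanned at time }t)\le1-\tfrac12m^{-C_\ell}+t\delta(R).
\]
\end{lemma}

\begin{proof}
Write the configuration $\zeta$ above into $B(x,2\ell)$. All segments of levels $\ell\le j<m$ are still rich afterwards. Indeed, if $j+1+3s\le3\ell$, richness depends only on $B(x,3\ell)$, where the new configuration is at most $\zeta$. Otherwise it depends only on $B(x,2m)\setminus B(x,2\ell)$, where nothing has changed. By \eqref{eq:stable}, Lemma \ref{lem:rich} with radius $R/2$, and a union bound, $B(x,m)$ is spanned at any given later time $t$ with conditional probability at least $1/2-t\delta(R)$.
\end{proof}

Let $L$ be large, and set
\[
m=L^{1/(6C_\ell)},\qquad T=L^{d+3},\qquad Q_z=B(Lz,L)\quad(z\in\Z^d).
\]

\begin{definition}
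The cube $Q_z$ is \emph{good} if all its segments of $m$ sites are rich, and $B(Lz,L/2)$ contains $L^{1/3}$ $m$-seeds at mutual distance more than $2\sqrt L$. Otherwise it is \emph{bad}.
\end{definition}

Being good is a decreasing event that depends only on $B(Lz,2L)$. There are at least $cL$ independent candidates for the seeds. Hence
\begin{equation}\label{eq:likely}
\pi(Q_z\text{ is bad})\le\delta(L),\qquad\mu_{q_0}(Q_z\text{ is bad})\le\delta(L),
\end{equation}
where the constants in the second bound depend on $q_0$. Moreover, if $Q_z$ is initially good, then every $B(Lz,2L)$-process satisfies
\begin{equation}\label{eq:stay}
\bP(Q_z\text{ is spanned at all times }t\le T)\ge1-\delta(L).
\end{equation}
To see this, apply Lemma \ref{lem:seed} with $R=\sqrt L$ and \eqref{eq:product} to the seeds, and Lemma \ref{lem:rich} to the segments. By Lemma \ref{lem:bp}(a), $Q_z$ is spanned at any given time $t\le T+1$ except with probability $\delta(L)$. A failure lasts until the next ring in $Q_z$, so integrating over $t$ gives \eqref{eq:stay}.

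Let $\cN=\{u\in B(0,4):u_1+u_2=1\}$. Call $z$ \emph{protected} if all the cubes $Q_{z+u}$, $u\in\cN$, are good, or all the cubes $Q_{z-u}$, $u\in\cN$, are good.

\begin{proposition}\label{prop:rule}
If $Z$ is a finite set of sites protected in $\eta$, then FA-2f started from $\eta$ satisfies
\[
\bP(Q_z\text{ is bad at time $T$ for all }z\in Z)\le\delta(L)^{|Z|}.
\]
\end{proposition}

\begin{proof}
At least $21^{-d}|Z|$ of the cubes $B(Lz,10L)$, $z\in Z$, are disjoint. By \eqref{eq:product}, it is enough to prove the bound $\delta(L)$ for one protected site $z$ and every $B(Lz,10L)$-process.

Let $B=B(Lz,4L)$ and $\Delta=B(Lz,5L)$. By \eqref{eq:likely} and Propositions \ref{prop:ins}(a) and \ref{prop:pers}, there are $\delta_0=\delta(L)$ and a function $V\ge0$ of the spins in $B$, with $\pi(V)\le\delta_0^2$, such that from any starting point $\zeta$,
\begin{equation}\label{eq:settled}
\bP(Q_z\text{ is bad at time }t)\le V(\zeta)+\delta(L),\qquad t\le T.
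\end{equation}
Let $A=\{\zeta:B\subseteq[\zeta]_\Delta,\ V(\zeta)>\delta_0\}$, and let $\theta$ be the first time the process is outside $A$. Lemma \ref{lem:bp}(b,d) gives $E_\Delta\1_A\le2\delta_0$. With $M=4(5L)^{d+2}$, Proposition \ref{prop:ins}(c) yields $\bP(\theta>M)\le1/2$ from any starting point. Thus $\bP(\theta>T)\le2^{-\lfloor T/M\rfloor}\le\delta(L)$.

By \eqref{eq:stay}, the cubes protecting $z$ stay spanned up to time $T$, except with probability $\delta(L)$. Their union is a connected subset of $\Delta$ whose bounding box contains $B$. So on this event $B\subseteq[\eta(t)]_\Delta$ for all $t\le T$. Hence, except with probability $\delta(L)$, we have $\theta\le T$ and $V(\eta(\theta))\le\delta_0$. We conclude by applying \eqref{eq:settled} from time $\theta$.
\end{proof}

\subsection{Coupling in good regions}

Call $x$ \emph{safe} in $\eta$ if every cube $Q_z$ that meets $B(x,2T^2)$ is good.

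\begin{lemma}\label{lem:couple}
If $\zeta$ and $\zeta'$ differ only at $x$, and $x$ is safe in both, then $\|P_T(\zeta,\cdot)-P_T(\zeta',\cdot)\|_{\rm TV}\le\delta(L)$.
\end{lemma}

\begin{proof}
Let $f=f_t$ be the density of $P_t(\zeta,\cdot)$ on all of $\Omega_\Lambda$. Put
\[
K_B(f)=\pi\bigl(f\log(f/\pi_Bf)\bigr),\qquad v_y=\pi\bigl(\Var_y\sqrt f\bigr),\qquad\sigma_y=\sigma_y(f).
\]
The conditional entropy $K_B$ is convex in $f$. Since $\pi$ is a product measure, it is increasing and subadditive in $B$. The two-point logarithmic Sobolev inequality gives $K_{\{y\}}\le Cv_y$.

Let $\Pi_y=1+\cL^y$. By convexity, $\frac d{dt}K_B(f)\le\sum_y\bigl(K_B(\Pi_yf)-K_B(f)\bigr)$. If $y\in B$, then $\pi_B\Pi_y=\pi_B$, and the summand equals $-\pi(c_yf\log(f/\pi_yf))\le-\sigma_y$. If $y$ is neither in nor next to $B$, then $\Pi_y$ commutes with $\pi_B$, and the summand is non-positive by the data processing inequality. For $y$ in the outer boundary $\partial B$, we have
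\[
K_B(\Pi_yf)\le K_{B\cup\{y\}}(\Pi_yf)\le K_{B\cup\{y\}}(f)\le K_B(f)+Cv_y .
\]
Altogether, $\frac d{dt}K_B\le-\sum_{y\in B}\sigma_y+C\sum_{y\in\partial B}v_y$.

Fix $x'\in B(x,T^2)$. Put $\xi=L^{d+2}$, $\phi(y)=e^{-\|y-x'\|/\xi}$ and $S=\sum_{j\ge0}(e^{-j/\xi}-e^{-(j+1)/\xi})K_{B(x',j)}$. Then
\begin{equation}\label{eq:S}
S\le C\sum_y\phi(y)v_y,\qquad S'\le-\sum_y\phi(y)\sigma_y+\frac C\xi\sum_y\phi(y)v_y .
\end{equation}
If $\|y-x'\|\le T^2$, then $y$ lies in an initially good cube $Q$. We bound $\Var_Q\sqrt f$ by centring $\sqrt f$ at $\pi_Q(\sqrt f\mid\cS(Q))$. This gives
\[
v_y\le\pi\bigl(\Var_Q\sqrt f\bigr)\le\Theta(2L+1)\sum_{y'\in Q}\sigma_{y'}+\pi(f\1_{\cS(Q)^c})+2\pi(\cS(Q)^c).
\]
For $t\le T$ the last two terms are at most $\delta(L)$, by \eqref{eq:stay} and Lemma \ref{lem:bp}(b). The remaining sites $y$ have total weight at most $\delta(L)$. Hence $\sum\phi(y)v_y\le L^{d+1}\sum\phi(y)\sigma_y+\delta(L)$, and \eqref{eq:S} gives $S'\le-cL^{-d-1}S+\delta(L)$. Since $S(0)\le C\xi^d$, we obtain $K_{\{x'\}}(f_T)\le2\xi S(T)\le\delta(L)$.

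Let $B=B(x,T^2)$. Subadditivity and Pinsker's inequality give $\pi|f_T-\pi_Bf_T|\le\delta(L)$. The same holds for the process started from $\zeta'$. Finally, $\pi_Bf_T$ is the density of the marginal outside $B$, and the two such marginals are within $\delta(L)$ by the bound on chains.
\end{proof}

For a function $f$, define the squared gradient, maximised over all ways of adding zeros,
\[
G_x[f](\eta)=\max\bigl\{(f(\zeta)-f(\zeta'))^2:\ \zeta,\zeta'\le\eta,\ \ \zeta=\zeta'\text{ off }x\bigr\}.
\]
Joining two configurations $\omega,\omega'$ through $\omega\wedge\omega'$ gives
\begin{equation}\label{eq:path}
|f(\omega)-f(\omega')|\le\sum_{y:\,\omega_y>\omega'_y}G_y[f](\omega)^{1/2}+\sum_{y:\,\omega_y<\omega'_y}G_y[f](\omega')^{1/2}.
\end{equation}
Also let $P^*g(\eta)=\max_{\zeta\le\eta}P_Tg(\zeta)$. Let $\chi$ be the probability on $\Z^d$ with $\chi(v)$ proportional to $1$ for $\|v\|<T^2$, and to $e^{-\|v\|/2}$ otherwise.

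\begin{lemma}\label{lem:grad}
We have $G_x[P_Tf]\le\lambda_x\sum_y\chi(y-x)\,P^*G_y[f]$, where $\lambda_x(\eta)=\delta(L)$ if $x$ is safe in $\eta$, and $\lambda_x(\eta)=CT^{4d}$ otherwise.
\end{lemma}

\begin{proof}
Let $\zeta,\zeta'\le\eta$ differ only at $x$. Let $a_k$ be the total variation distance between the marginals of $P_T(\zeta,\cdot)$ and $P_T(\zeta',\cdot)$ on $\{y:\|y-x\|\ge k\}$. The bound on chains gives $a_k\le e^{-k}$ for $k\ge T^2$. If $x$ is safe in $\eta$, then it is safe in $\zeta$ and $\zeta'$, so $a_k\le a_0\le\delta(L)$ by Lemma \ref{lem:couple}.

There is a single coupling under which each $y$ is a site of disagreement with probability at most $b_y:=a_{\|y-x\|}$ (see \cite{Go}). Indeed, match as much mass as possible between equal configurations, then as much of the rest as possible between configurations that agree off $B(x,0)$, then off $B(x,1)$, and so on. By \eqref{eq:path} and two applications of Cauchy--Schwarz,
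\[
(P_Tf(\zeta)-P_Tf(\zeta'))^2\le4\Bigl(\sum_y\sqrt{b_y\,P^*G_y[f](\eta)}\Bigr)^2\le4\Bigl(\sum_y\sqrt{b_y}\Bigr)\sum_y\sqrt{b_y}\,P^*G_y[f](\eta).
\]
Always $\sqrt{b_y}\le CT^{2d}\chi(y-x)$, and $\sum_y\sqrt{b_y}\le\delta(L)$ if $x$ is safe.
\end{proof}

The operator $P^*$ is monotone and sublinear. Iterating Lemma \ref{lem:grad} therefore gives
\begin{equation}\label{eq:iter}
G_{x_0}[P_{NT}f]\le\sum_{x_1,\dots,x_N}\ \prod_{i=1}^N\chi(x_i-x_{i-1})\ \|G_{x_N}[f]\|_\infty\ W_{x_0,\dots,x_{N-1}},
\end{equation}
where $W_{x_0,\dots,x_{N-1}}=\lambda_{x_0}P^*\bigl(\lambda_{x_1}P^*(\cdots P^*\lambda_{x_{N-1}})\bigr)$.

\subsection{Witness cycles}

We show that most points along any fixed sequence $x_0,\dots,x_{N-1}$ are safe. We treat two kinds of initial law $\nu$ on $\Omega_\Lambda$ together.
\begin{enumerate}[(I)]
\item $\Lambda$ is arbitrary and $\nu$ is stochastically smaller than $\mu_{q_0}$. We put $n_0=0$, and constants may depend on $q_0$.
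\item $\Lambda=\Lambda_n$ and $\nu$ is arbitrary. We put $n_0=10n$.
\end{enumerate}

\begin{proposition}\label{prop:witness}
In both cases $L$ can be fixed, independently of $\Lambda$, so that $\nu(W_{x_0,\dots,x_{N-1}})\le e^{-2N}$ for all $N\ge8n_0$ and all $x_0,\dots,x_{N-1}$. Consequently,
\begin{equation}\label{eq:final}
\nu\bigl(G_x[P_{NT}f]\bigr)\le e^{-2N}\sum_y\chi^{*N}(y-x)\,\|G_y[f]\|_\infty .
\end{equation}
\end{proposition}

\begin{proof}
Choosing maximisers in $P^*$, we can write $\nu(W_{x_0,\dots,x_{N-1}})=\bE\prod_{i<N}\lambda_{x_i}(\eta^i)$. Here $\eta^0\sim\nu$ and, given the past, $\eta^{i+1}$ has law $P_T(\zeta,\cdot)$ for some $\zeta\le\eta^i$.

Call the point $(z,i)$ bad if $Q_z$ is bad in $\eta^i$. Its \emph{height} is $z_1+z_2$. A bad point with $i\ge1$ is a \emph{fault} if $z$ is protected in $\eta^{i-1}$. In case (I), the bad points with $i=0$ are also called faults. Protection is a decreasing event. So by Proposition \ref{prop:rule}, and by \eqref{eq:likely} and finite range dependence at time zero,
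\begin{equation}\label{eq:faults}
\bP(\text{$k$ given distinct points are all faults})\le\delta(L)^k .
\end{equation}

We claim that every bad point $(z,i)$ with $i\ge2n_0$ has a \emph{witness}. This is a walk from $(z,i)$, with steps $(\pm u,\pm1)$, $u\in\cN$, that stays at times at most $i$, visits $k\ge1$ distinct faults, and has at most $8k$ steps. The construction is that of Toom cycles \cite{SST}.

A bad point $(z',j)$ with $j\ge1$ that is not a fault has two bad children at time $j-1$: a first child in $z'+\cN$ and a second child in $z'-\cN$. Unfold these choices into a finite binary tree rooted at $(z,i)$. Walk around the tree depth first, always visiting the first child first. Each step changes the height by one. The height falls only when we return from a first child or descend to a second child. Hence there are exactly two falls between consecutive leaves, and none before the first leaf or after the last. Whenever two leaves occupy the same point, delete the part of the walk between them. This preserves the property just stated. We end with a closed walk with $k$ distinct leaves and $2(k-1)$ falls, and so with $4(k-1)$ steps.

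This is a witness unless we are in case (II) and the walk reaches time zero. In that event, stop it when it first does so. Let $l\ge i\ge2n_0$ be its length and $k$ the number of earlier leaves, all of which are faults. The height has risen by $l-4k$. If $Q_{z'}$ is bad then $B(Lz',2L)$ meets $\Lambda_n$, so heights of bad points differ by at most $n_0\le l/2$. Thus $l\le8k$, and the claim follows.

Call a time $i$ unsafe if $x_i$ is not safe in $\eta^i$. Suppose that at least $N/4$ times in $[2n_0,N)$ are unsafe. Take the last of them, $i_1$, and a witness with $k_1$ faults for a bad cube meeting $B(x_{i_1},2T^2)$. Repeat with the last such time before $i_1-8k_1$, and so on. The intervals $[i_j-8k_j,i_j]$ are disjoint and cover these unsafe times. So we find $k=\sum_jk_j\ge N/36$ distinct faults. There are at most $2^N$ choices for the times $i_j$. Given $k$, there are at most $(CT^{2d})^k$ choices for the numbers $k_j$, the starting points, the walks, and the positions of the faults on them. By \eqref{eq:faults}, our supposition has probability at most
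\[
2^N\sum_{k\ge N/36}\bigl(CT^{2d}\delta(L)\bigr)^k\le\delta(L)^N .
\]
Otherwise at least $N/2$ times are safe. Hence
\[
\bE\prod_{i<N}\lambda_{x_i}(\eta^i)\le(CT^{4d})^N\bigl(\delta(L)^N+\delta(L)^{N/2}\bigr),
\]
which is at most $e^{-2N}$ for large $L$. Now \eqref{eq:final} follows from \eqref{eq:iter}.
\end{proof}

\subsection{Proof of Theorem \ref{th:mix}}

Let $0\le f\le1$ and $N\ge80n$. Apply \eqref{eq:final} in case (II), with $\nu$ a point mass. It gives $G_x[P_{NT}f]\le e^{-2N}$ everywhere. By \eqref{eq:path}, any two values of $P_{NT}f$ differ by at most $n^de^{-N}$. Hence $d_n(NT)\le n^de^{-N}$. Since $T$ is now a constant and $d_n$ is non-increasing, the upper bounds follow.

The lower bound is \cite[Proposition 3.12]{HT}, a consequence of finite speed of propagation. It states that, for any update family and $q>0$, there is $C$ such that $t^{(n)}_{\rm mix}(\varepsilon)\ge n/C$ for every $\varepsilon\in(0,1)$ and all large $n$. \qed

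\subsection{Proof of Theorem \ref{th:exp}}

We may assume $q_0\le q$. Fix a finite $\Lambda\supseteq\supp f$ and set the initial spins off $\Lambda$ to zero. Then both $\nu$ and $\pi$ fall under case (I). Write $t=NT+u$ with $0\le u<T$, and let $g=P_uf$. The bound on chains gives
\[
\sum_y\|G_y[g]\|_\infty^{1/2}\le2\|f\|_\infty|\supp f|\,e^{2dT}.
\]
Since $\chi$ has all moments, Cauchy--Schwarz with the weight $(1+\|v\|)^{d+1}$ gives $\sum_v\chi^{*N}(v)^{1/2}\le C(1+N)^{(d+1)/2}$. Let $\mathbf 0$ be the empty configuration. By \eqref{eq:path} and \eqref{eq:final},
\[
\nu\bigl|P_tf-P_tf(\mathbf 0)\bigr|\le\sum_x\nu\bigl(G_x[P_{NT}g]\bigr)^{1/2}\le C\|f\|_\infty|\supp f|\,e^{-N/2}.
\]
The same bound with $\pi$ in place of $\nu$ controls $|\pi(f)-P_tf(\mathbf 0)|$. The constants do not depend on $\Lambda$, so we can let $\Lambda$ increase to $\Z^d$ with $t$ fixed. \qed

\subsection{Proof of Theorem \ref{th:stat}}\label{sec:stat}

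We first check that $\mu_q^R$ is well defined. This is clear if $R$ is finite. If $R$ has at least two infinite sides, Lemma \ref{lem:bp}(b,d) shows that the limit is the restriction of $\mu_q$ to $R$. Suppose that exactly one side is infinite. Condition $\mu_q$ on the event that $R_k$ has no full extreme layer and no two consecutive full layers. By the Harris inequality, there is an empty layer with probability tending to one. By Lemma \ref{lem:bp}(c), this measure is therefore within $o(1)$ of $\mu_q(\cdot\mid\cS(R_k))$ in total variation. Under it the full layers form a one-dimensional hard-core gas, given which the layers are independent. So it has a limit that depends only on $R$.

Let $\mu$ be stationary on $\Z^d$. Let $f_j$ be the density of its marginal on $B_j=B(0,j)$ with respect to $\mu_q$. The process started from $\mu$, restricted to $\Lambda=B_{2r+1}$, is a $B_{2r}$-process. Dividing Proposition \ref{prop:ins}(b) by $t$ and letting $t\to\infty$, we get $\sigma_y(f_{r+1})\le\delta(r)$ for $y\in B_r$. Since $\sigma_y(f_j)$ increases with $j$, it follows that $\sigma_y(f_j)=0$ whenever $y\in B_{j-1}$. In other words, $f_j$ is unchanged by legal flips in $B_{j-1}$. This is detailed balance, so $\mu$ is reversible.

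It also follows that $\mu(g)=\mu(E_{B_k}g)$ for every local $g$ and every $k$. As $k\to\infty$, the sets $[\eta]_{B_k}$ increase to $[\eta]$, and each box of $[\eta]$ is an increasing limit of boxes of $[\eta]_{B_k}$. Hence $E_{B_k}g(\eta)\to\mu_q^{[\eta]}(g)$ for every $\eta$. Dominated convergence completes the proof. \qed

\begin{thebibliography}{99}

\bibitem{AALV} D.~Aharonov, I.~Arad, Z.~Landau and U.~Vazirani, \emph{The detectability lemma and its applications to quantum Hamiltonian complexity}, New J. Phys. \textbf{13} (2011), 113043.

\bibitem{AL} M.~Aizenman and J.~L.~Lebowitz, \emph{Metastability effects in bootstrap percolation}, J. Phys. A \textbf{21} (1988), 3801--3813.

\bibitem{BCMRT} O.~Blondel, N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, \emph{Fredrickson--Andersen one spin facilitated model out of equilibrium}, Markov Process. Related Fields \textbf{19} (2013), 383--406.

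\bibitem{CMRT} N.~Cancrini, F.~Martinelli, C.~Roberto and C.~Toninelli, \emph{Kinetically constrained spin models}, Probab. Theory Related Fields \textbf{140} (2008), 459--504.

\bibitem{Ch} P.~Chleboun, \emph{Linear time mixing and pre-cutoff for oriented kinetically constrained models}, arXiv:2609.30585.

\bibitem{CFM} P.~Chleboun, A.~Faggionato and F.~Martinelli, \emph{Mixing time and local exponential ergodicity of the East-like process in $\Z^d$}, Ann. Fac. Sci. Toulouse Math. \textbf{24} (2015), 717--743.

\bibitem{CM} P.~Chleboun and F.~Martinelli, \emph{Mixing time bounds for oriented kinetically constrained spin models}, Electron. Commun. Probab. \textbf{18} (2013), no.~60.

\bibitem{FA} G.~H.~Fredrickson and H.~C.~Andersen, \emph{Kinetic Ising model of the glass transition}, Phys. Rev. Lett. \textbf{53} (1984), 1244--1247.

\bibitem{GLM} S.~Ganguly, E.~Lubetzky and F.~Martinelli, \emph{Cutoff for the East process}, Comm. Math. Phys. \textbf{335} (2015), 1287--1322.

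\bibitem{GM} M.~G{\l}uchowski and G.~Menz, \emph{Ergodicity without monotonicity: patch-positive spin systems}, arXiv:2611.17861.

\bibitem{Go} S.~Goldstein, \emph{Maximal coupling}, Z. Wahrsch. Verw. Gebiete \textbf{46} (1979), 193--204.

\bibitem{HMT} I.~Hartarsky, F.~Martinelli and C.~Toninelli, \emph{Sharp threshold for the FA-2f kinetically constrained model}, Probab. Theory Related Fields \textbf{185} (2023), 993--1037.

\bibitem{HT} I.~Hartarsky and C.~Toninelli, \emph{Kinetically constrained models}, Springer, 2025; arXiv:2412.13634.

\bibitem{HfT} I.~Hartarsky and F.~L.~Toninelli, \emph{Kinetically constrained models out of equilibrium}, Probab. Math. Phys. \textbf{5} (2024), 461--489.

\bibitem{HS} R.~A.~Holley and D.~W.~Stroock, \emph{In one and two dimensions, every stationary measure for a stochastic Ising model is a Gibbs state}, Comm. Math. Phys. \textbf{55} (1977), 37--45.

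\bibitem{LP} D.~A.~Levin and Y.~Peres, \emph{Markov chains and mixing times}, 2nd ed., American Mathematical Society, 2017.

\bibitem{LS} N.~Lin and A.~Smith, \emph{Cutoff and a limit shape for the North-East model in the open ergodic regime}, arXiv:2612.15842.

\bibitem{MST} F.~Martinelli, A.~Shapira and C.~Toninelli, \emph{Long time behaviour of one facilitated kinetically constrained models: results and open problems}, arXiv:2510.20461.

\bibitem{SST} J.~M.~Swart, R.~Szab\'o and C.~Toninelli, \emph{Peierls bounds from Toom contours}, arXiv:2202.10999.

\bibitem{To} A.~L.~Toom, \emph{Stable and attractive trajectories in multicomponent systems}, in Multicomponent Random Systems, Dekker, 1980, 549--575.

\end{thebibliography}
\end{document}
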